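# Shortest Path in a Polygon in Near-Linear Time using Constant Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a simple polygon with $n$ vertices, stored in read-only memory. With $O(m)$ words of work space, the fastest known algorithms for the shortest path between two points of $P$ take $O(n^2/m)$ time. We give a deterministic algorithm that takes $O(n\log^7 n)$ time and uses $O(1)$ words. With $O(\log n)$ words the time drops to $O(n\log^2 n)$, and with $n^{\varepsilon}$ words it drops to $O(n\log n)$.

The algorithms roll a tangent segment along the path, looking only at edges whose indices are close to those it touches. Errors caused by other edges are detected later. They can be undone by rolling backward, so almost nothing has to be remembered.

## 1. Introduction

An algorithm that cannot write on its input, and has little memory of its own, usually pays by reading the input many times. Sometimes this is unavoidable: for sorting, the product of time and space must be essentially quadratic [Bea91]. The known algorithms for shortest paths in a simple polygon also have a quadratic product. We show that for this problem the product can be near-linear, even with constant space.

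**The model.** The input is a read-only array with random access, and the output goes to a write-only stream. The work space, including the recursion stack, has $O(m)$ words. A word holds either a number of the kind used for coordinates, or an $O(\log n)$-bit integer with the usual arithmetic and shifts. See the survey [BKM18] for background.

**The problem.** Given a simple polygon $P$ with $n$ vertices and points $s,t\in P$, we must list, in order, the vertices of the shortest path $\pi$ from $s$ to $t$ inside $P$.

With linear space this takes linear time [LP84, GHL+87, Cha91]. With constant space, $O(n^2)$ time suffices [AMRW11, AMW11]. Asano et al. [ABB+13] achieved $O(n^2/m)$ time after quadratic preprocessing. Har-Peled [Har16] removed the preprocessing, obtaining $O(n^2/m)$ expected time for $m=O(n/\log^2 n)$, and asked whether this bound can be beaten. Oh and Ahn [OA19] made the bound deterministic and extended it to all $m\le n$. To our knowledge, theirs is the best previous result. Even for monotone polygons, the bound given by Barba et al. [BKL+15] is $O(n^2/m)$.

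**The new bounds.** We answer Har-Peled's question affirmatively (Theorem 4.2).

| Work space (words) | Previous time [OA19] | New time |
|---|---|---|
| $O(1)$ | $O(n^2)$ | $O(n\log^7 n)$ |
| $O(\log n)$ | $O(n^2/\log n)$ | $O(n\log^2 n)$ |
| $O(n^\varepsilon)$, fixed $0<\varepsilon<1$ | $O(n^{2-\varepsilon})$ | $O(n\log n)$ |

The new bounds are worst-case, and they improve on $O(n^2/m)$ for every $m=o(n/\log n)$. We claim no improvement for larger $m$.

**Sketch of the new algorithm.** Take a segment tangent to $\pi$, extend it both ways until it hits the boundary, and roll it from $s$ to $t$. Its points of contact advance monotonically along the two boundary chains from $s$ to $t$. It therefore undergoes $O(n)$ combinatorial changes, and finding each one by a scan of $P$ gives a quadratic algorithm.

Instead, we scan only a *window* of edges whose indices are close to the current contacts. This can go wrong, since an edge with a distant index may be nearby in the plane. Two facts keep the errors under control. First, one test at the end of a run of steps certifies the whole run. Second, if the test fails, then the true tangent is about to make a long jump in index, and the skipped edges pay for the wasted work. Windows of geometrically growing sizes, with one saved position per size, give an algorithm using $O(\log n)$ words.

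**Dispensing with the saved positions.** A tangent can be rolled backward as easily as forward. After a failed test, we can thus find the last correct position by moving back and forth along the erroneous run itself. The recursion then needs only $O(\log\log n)$ bits at each of $O(\log n/\log\log n)$ levels, and the whole stack fits in $O(1)$ words.

**Related ideas.** Ahn et al. [AOS+19] sweep a tangent along a shortest path, in linear space, to solve a visibility problem. Shrinking the remaining polygon by one scan at a time appears in the quadratic constant-space algorithms cited above. Computing visibility for subchains in isolation, and then correcting it at larger scales, is central to Chazelle's triangulation algorithm [Cha91]; see also [DI26]. Checkpoints at several scales are used in the compressed stack of [BKL+15], and running a computation backward to save space goes back to Bennett [Ben73]. Our proofs rely on none of these results.

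**Paper organization.** Section 2 defines an abstract problem, listing a *track*, and solves it in little space. Section 3 shows that the rolling tangent is an instance of it. Section 4 derives the shortest path algorithm.

## 2. Listing a track in little space

### 2.1. Formal definition of a track system

The following example is a useful guide to the definition.

**Example 2.1.** The input is an array of points sorted from left to right, and we want their upper hull. A *state* is a pair of indices $u<w$, with *rank* $u+w$. A *move* leads from $(u,w)$ to $(w,w')$. A state is *clear* in a subset $W$ of the points if $W$ contains the points $u,\dots,w$ and has no point above the line through $u$ and $w$. For small $W$, moves between clear states are cheap to find, but they may follow a false hull. However, if the first and last edges of such a run are true hull edges, then all its edges are.

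In general, the input is a cyclic array of $n$ items. A *window* consists of four nonempty intervals of the array, and we often identify it with their union. A window $U$ is a *subwindow* of $W$ if each interval of $U$ lies in the corresponding interval of $W$. In the *full* window, every interval is the whole array.

**Definition 2.2.** A *track system* consists of *states* and *moves*. A state $x$ is encoded in $O(1)$ words. It has an integer *rank* $r(x)\in[0,N)$, where $n\le N=O(n)$, and four *anchors* in $\{1,\dots,n\}$, all computable in constant time. A move $x\to y$ has *length* $r(y)-r(x)\ge1$, and corresponding anchors of $x$ and $y$ differ by at most this length.

For each window $W$, some states and moves are *clear in $W$*. Both ends of a clear move are clear. We require the following.

- **Determinism.** A state has at most one outgoing and at most one incoming move that is clear in $W$. One can find these moves, and test whether the state is clear in $W$, in $O(|W|)$ time using $O(1)$ words.
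- **Restriction.** Let a move of length $g$ be clear in $W$, and let $x$ be one of its ends. The move is clear in every subwindow of $W$ that contains all items within distance $g$ of the anchors of $x$.
- **Contiguity.** Let $U$ be a subwindow of $W$, and let $x_0\to\cdots\to x_\ell$ be moves that are clear in $U$. If $x_0$ and $x_\ell$ are clear in $W$, then all these moves are clear in $W$.

The *$W$-path* of $x$ is the maximal sequence of moves through $x$ that are clear in $W$. We write $\mathrm{next}^{\delta}_W(x)$ for the neighbor of $x$ on it in direction $\delta\in\{+,-\}$, omitting $\delta$ for the forward direction. The *track* is the path in the full window, followed forward from a given initial state. Our task is to list its states in order.

#### 2.1.1. Cells and windows

Fix a power of two $B\ge8$, and let $h=\lceil\log_B N\rceil$. The *$j$-cell* of $x$ consists of the states $y$ with $\lfloor r(y)/B^j\rfloor=\lfloor r(x)/B^j\rfloor$. A path has at most one state in a $0$-cell, and all states lie in one $h$-cell.

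To *open a level-$j$ window* $W$ at $x$, round each anchor of $x$ down to a multiple of $B^j$, called a *center*. The corresponding interval consists of the items within cyclic distance $2B^{j+1}$ of the center. Thus $|W|=O(B^{j+1})$, and a level-$h$ window is full. The *range* of $W$ is the part of the $W$-path of $x$ that lies in the $j$-cell of $x$.

**Lemma 2.3.** *Let $y$ be in the range of a level-$j$ window $W$. Each anchor of $y$ is within $2B^j$ of its center, and $W$ contains all items within distance $B^{j+1}$ of these anchors. For $k<j$, the level-$k$ window opened at $y$ is a subwindow of $W$.*

*Proof.* Rounding changes an anchor by less than $B^j$, and so does moving along a path inside a $j$-cell. The other claims follow from $2B^j+B^{j+1}\le2B^{j+1}$ and $2B^j+B^k+2B^{k+1}\le5B^j\le 2B^{j+1}$. ∎

The next lemma describes how a small window can mislead us.

**Lemma 2.4.** *Let $y_0$ be clear in a level-$j$ window $W$ and lie in its range. Let $U$ be the level-$k$ window opened at $y_0$, where $k<j$. Fix a direction, and let $y_0,\dots,y_b$ be the $U$-path from $y_0$ to the end of its $k$-cell. Let $y_a$ be the last of these states that is clear in $W$. Then:*

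*(A) $y_0,\dots,y_a$ is the $W$-path from $y_0$ to the end of the $k$-cell.*

*(B) If $a<b$, then $y_a$ has no move in this direction that is clear in $W$ and has length at most $B^{k+1}$.*

*Proof.* By contiguity, $y_0,\dots,y_a$ is part of the $W$-path. Suppose that $y_a$ has a move as in (B). By Lemma 2.3 and restriction, this move is clear in $U$, so it is the next move of the $U$-path. Its other end is clear in $W$, and hence is not $y_{a+1}$. Therefore $a=b$, and the move leaves the $k$-cell. This proves (B). It also proves (A), since moves inside a $k$-cell are shorter than $B^k$. ∎

### 2.2. An algorithm using logarithmic space

#### 2.2.1. Description of the algorithm

Here $B=8$. All procedures in this paper act on one global state $x$.

```
Advance(j):
    W ← the level-j window opened at x;  k ← j−1
    while next_W(x) exists and lies in the j-cell of x:
        x ← next_W(x);  z ← x
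        Advance(k)
        if x is not clear in W:  x ← z;  k ← k−1
```

A recursive call *fails* if its result is not clear in $W$, and *succeeds* otherwise. A call at level $0$ does not move $x$, so it succeeds.

#### 2.2.2. Analysis

**Lemma 2.5.** *`Advance`$(j)$ moves $x$ along its $W$-path to the last state in its $j$-cell. It takes $O((j+1)8^j)$ time and uses $O(j+1)$ words.*

*Proof.* By induction and Lemma 2.4(A), successful calls follow the $W$-path, and failed calls are undone. This gives correctness, and the space bound is clear.

Let $x^*$ be the final state, and let $\sigma$ be the rank of $x^*$ minus the initial rank. Let $\gamma$ be the length of the move out of $x^*$ on the $W$-path, or $\infty$ if there is none.

We claim that if any call fails, then $\gamma>B^j$, and the cell of every failed call contains $x^*$. The first failure is at level $j-1$. By Lemma 2.4(B), the last state of the $W$-path in its cell has no move of length at most $B^j$, so this state is $x^*$. Now suppose that a call fails at level $k$ in a cell $J$ containing $x^*$. All later calls take place in $J$. If one fails at level $k-1$, the last state of the $W$-path in its cell has no move of length at most $B^k$. That state is the last one in $J$, namely $x^*$. The claim follows.

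Consequently, each level $k$ has at most $B$ successes and one failure, and the cells of the successful calls are disjoint. Choose a constant $c$ such that the work outside recursive calls is at most $cB^j$ for each value of $k$. Put $\varphi=\sigma+\min(\gamma,B^j)\le2B^j$. We prove by induction that the time is at most
$$c(j+1)(B^j+2\varphi).$$

Consider a successful call at level $k$, and the move of the $W$-path out of its final state. If this move has length at most $B^k$, then it is also clear in the window of that call, by restriction. So the call's value of $\varphi$ is at most the rank it gains, plus the length of this move capped at $B^k$. These portions of the $W$-path are disjoint for different calls. Hence the successful calls take total time at most
$$cj\bigl(B^j+2\sigma+2\min(\gamma,B^{j-1})\bigr).$$

If nothing fails, the remaining work is at most $cB^j$, and we are done. Otherwise $\varphi=\sigma+B^j$. The work outside recursive calls is at most $cjB^j$, and the failed calls cost at most $5cj\sum_{k<j}B^k\le\frac57cjB^j$. The total is at most
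$$cj(B^j+2\sigma)+cjB^j\left(\tfrac14+1+\tfrac57\right)\le cj(B^j+2\varphi).\qquad∎$$

We cannot print states while `Advance` runs, since they may be retracted. Instead, we use it to divide the track.

**Theorem 2.6.** *For $\log n\le m\le n$, the track can be listed in $O\bigl(n\log^2n/\log(2m/\log n)\bigr)$ time using $O(m)$ words.*

*Proof.* Let $d=1+\lfloor\log_8(m/\log n)\rfloor$. One call to `Advance`$(h)$ finds the last state of the track. We now show how to list a stretch of the track that lies in one $j$-cell, given its first and last states. For $j=0$ this is trivial.

Otherwise, let $j'=\max(j-d,0)$, and run `Advance`$(j)$ from the first state. Keep a list of the moves that pass from one $j'$-cell to another, and truncate it whenever a saved state is restored. Ranks increase along the list, so it has at most $8^d$ entries at any time.

The moves of the stretch are shorter than $8^j$. By restriction, the stretch is therefore a prefix of the path followed by `Advance`$(j)$. The list cuts it into pieces, each lying in one $j'$-cell and having known first and last states. We recurse on these pieces in order.

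The recursion has $O(h/d)$ levels. Each visits a cell at most once, and so takes $O(Nh)$ time by Lemma 2.5. The space is $O(8^dh)=O(m)$. ∎

### 2.3. An algorithm using constant space

#### 2.3.1. Description of the algorithm

Now let $B$ be the smallest power of two that is at least $\max(8,\log n)$. Then $h=O(\log n/\log\log n)$, and in particular $h=O(B)$.

The procedure `Sweep` replaces `Advance`, and works in either direction. It enters every cell from a nearby state before recursing on that cell. This ensures that a backward sweep of the cell ends exactly where the forward sweep began.

```
Sweep(W, i, δ):
    for k = 0, ..., i−1:
        while next^δ_W(x) exists and lies in the (k+1)-cell of x:
            x ← next^δ_W(x)
            U ← the level-k window opened at x
            Sweep(U, k, δ)
            if x is not clear in W:  Repair(W, U, k, δ)

Repair(W, U, k, δ):
    for ℓ = k−1, ..., 0:
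        Sweep(U, ℓ+1, −δ)
        Sweep(U, ℓ, δ)
        while x is clear in W:
            if next^δ_U(x) is not clear in W:  return
            x ← next^δ_U(x)
            Sweep(U, ℓ, δ)
```

#### 2.3.2. Analysis

**Lemma 2.7.** *Let $x$ be in the range of a level-$j$ window $W$, and let $i\le j$. Then `Sweep`$(W,i,\delta)$ moves $x$ to the last state, in direction $\delta$, of its $W$-path in its $i$-cell. For each $k$, it performs at most $B-1$ iterations and calls `Repair` at most once.*

*Proof.* We use induction on $j$; "first" and "last" refer to direction $\delta$. Whenever the loop condition of `Sweep` is tested, $x$ is the last state of the $W$-path in its $k$-cell. This is trivial initially. If the condition is false, then $x$ is also last in its $(k+1)$-cell, as needed for the next value of $k$.

An iteration first moves to a state $y_0$ in a new $k$-cell. This move is shorter than $B^{k+1}$, so it is clear in $U$ by restriction. Thus $y_0$ is the *first* state of its $U$-path in this cell. In the notation of Lemma 2.4, the states of the $U$-path in the cell are exactly $y_0,\dots,y_b$, and those clear in $W$ are $y_0,\dots,y_a$. The recursive call ends at $y_b$. If $a=b$, the invariant is restored.

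If $a<b$, we show that `Repair` ends at $y_a$. Its invariant, at the start of iteration $\ell$, is that $x$ comes after $y_a$ and shares its $(\ell+1)$-cell. The backward sweep goes to the first of $y_0,\dots,y_b$ in that cell, which is not after $y_a$.

The procedure then traverses the $\ell$-cells one by one. Suppose that a sweep ends at a state $y_u$ with $u\le a$. Then $y_{u+1}$ exists, and it is clear in $W$ exactly when $u<a$. So the procedure either returns at $y_a$, or steps to a state that is not after $y_a$. If instead a sweep ends after $y_a$, then its $\ell$-cell contains $y_a$, which is the invariant for $\ell-1$. This cannot happen for $\ell=0$, so `Repair` returns at $y_a$. It makes at most $B$ forward sweeps for each $\ell$.

By Lemma 2.4(B), the loop for this value of $k$ ends right after a repair. Finally, each iteration enters a new $k$-cell of the same $(k+1)$-cell, so there are at most $B-1$ iterations. ∎

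**Lemma 2.8.** *The call in Lemma 2.7 takes $O(B^{i+6}+B^{j+4})$ time.*

*Proof.* Outside nested calls to `Sweep`, the call and its repairs perform $O(Bh^2)$ basic operations, each taking $O(B^{j+1})$ time. This is at most $AB^j$ in total, for some $A=O(B^4)$.

Let $C_i$ be the maximum time spent in nested calls, over all $j\geq i$. Then $C_0=0$, and
$$C_i\le\sum_{k<i}\Bigl[(B-1)(C_k+AB^k)+\sum_{\ell<k}\bigl(C_{\ell+1}+BC_\ell+(B+1)AB^k\bigr)\Bigr].$$
Put $c_i=\max_{k\le i}C_k/B^k$. The terms $(B-1)C_k$ sum to at most $c_{i-1}B^i$. The terms $C_{\ell+1}+BC_\ell$ sum to at most $8c_{i-1}B^{i-1}$. The remaining terms sum to $O(hAB^i)$. Thus
$$c_i\le(1+8/B)\,c_{i-1}+O(hA).$$
Since $h=O(B)$, we get $c_h=O(h^2A)=O(B^6)$. ∎

#### 2.3.3. The result

**Theorem 2.9.** *The track can be listed in $O(n\log^7n)$ time using $O(1)$ words.*

*Proof.* We call the following procedure with $i=h$ and a level-$h$ window opened at the initial state.

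```
List(W, i):
    if i = 0:  print x;  return
    loop:
        z ← x
        Sweep(W, i−1, +)
        more ← (next_W(x) exists and lies in the i-cell of x)
        x ← z
        if not more:  List(W, i−1);  return
        List(the level-(i−1) window opened at x, i−1)
        x ← next_W(x)
```

*Correctness.* The precondition is that $x$ is a track state in the range of $W$, and that the track and the $W$-path agree from $x$ to the end of its $i$-cell. The call prints this part of the track and ends at its last state.

The precondition clearly passes to `List`$(W,i-1)$. If `more` is true, consider the moves of the track from $x$ up to and including the one that leaves its $(i-1)$-cell. They stay in the $i$-cell, so they are shorter than $B^i$. By restriction, they are clear in the newly opened window. So the precondition holds for that call too, and correctness follows by induction.

*Time.* The calls to `List` that share one level-$j$ window have distinct parameters $i\le j$, and each makes at most $B$ sweeps. By Lemma 2.8, their total cost, excluding the other calls to `List`, is
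$$\sum_{i\le j}B\cdot O(B^{i+5}+B^{j+4})=O(B^{j+6}).$$
`List` opens at most one level-$j$ window per $j$-cell. Summing over all cells gives $O(hNB^6+B^{h+6})=O(n\log^7n)$.

*Space.* The copy $z$ is never needed across a call to `List`, so it can be global. The stack has depth $O(h)$. A frame holds $O(1)$ integers of size $O(h)$, a direction, a return address, and at most two windows.

We store a level-$j$ window $W$ by its centers modulo $8B^j$, which takes three bits per center. Whenever $W$ is used, $x$ lies in the range of $W$, or in the range of a lower-level window opened in the range of $W$. So each anchor of $x$ is within $3B^j$ of its center, and the centers can be recovered from $x$.

A frame thus takes $O(\log h)$ bits. The whole stack takes $O(h\log h)=O(\log n)$ bits, and is packed into $O(1)$ words. ∎

## 3. Rolling a tangent along the shortest path

In this section $s$ and $t$ are vertices of $P$, and no three vertices are collinear. We use the following standard facts [LP84, GHL+87]. Shortest paths in $P$ are unique and bend only around reflex vertices. A locally shortest path is shortest. Consequently, two shortest paths meet in a connected set.

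### 3.1. Construction

The boundary consists of two chains directed from $s$ to $t$: the counterclockwise chain $R$ and the clockwise chain $L$. The *inner side* is the left side of $R$ and the right side of $L$. Along each chain, give $s$ the *label* $0$, the first edge the label $1$, the next vertex the label $2$, and so on. The items of our array are the edges of $P$, in cyclic order starting at $s$. A window is identified with the union of its closed edges.

**Definition 3.1.** A *left bar* is a directed segment $pq$ with a *pivot* $v$ in its relative interior, such that:

- $v\notin\{s,t\}$ is a reflex vertex of $L$, and both its edges leave $v$ strictly to the left of $pq$;
- $p$ and $q$ lie in the relative interiors of edges $e$ and $f$ of $R$, and $v$ is strictly on the inner side of the lines of $e$ and $f$.

Its *type* is $(e,v,f)$. A *right bar* is defined by exchanging $L$ with $R$ and left with right. A bar may cross the boundary of $P$. It is *free* in $W$ if it meets $W$ only in $p$, $v$ and $q$.

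The segments $pv$ and $vq$ are the *back door* and the *front door*. Each door has one endpoint on each chain. This gives four *contacts*, two of which are the pivot. Their labels form a vector $\lambda\in\mathbb Z^4$, indexed by door and chain, which depends only on the type.

Rotation about the pivot is *forward* if it is counterclockwise for a left bar, or clockwise for a right bar. It slides $p$ and $q$ forward along their chain. A *turn* is a forward rotation, through a nonempty open interval of directions, during which the type does not change. Each door sweeps a triangle during a turn. The initial and final limit segments of a turn inherit its type, doors, contacts and vector $\lambda$.

**Definition 3.2.** A *state* is a pair $x=(x^-,x^+)$, where $x^-$ is the final limit of a turn and $x^+$ is the initial limit of a turn, such that:

- (S1) $x^-$ and $x^+$ lie on one directed line through two vertices. Each of these vertices lies on both $x^-$ and $x^+$, and is a contact of at least one of them.
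- (S2) $\lambda(x^-)\le\lambda(x^+)$ coordinatewise, and $\lambda(x^-)\ne\lambda(x^+)$.
- (S3) The pivot of $x^+$ equals the pivot of $x^-$, or is ahead of it on the line.

There is a *move* $x\to y$ if $x^+$ and $y^-$ are the initial and final limits of one turn.

Write $\mathrm{seg}(x)=x^-\cup x^+$. Each of the four contacts has a position $\alpha$ in $x^-$ and a position $\alpha'$ in $x^+$. By (S2), $\alpha$ equals or precedes $\alpha'$ on their chain. The *arc* of the contact is the part of the chain from $\alpha$ to $\alpha'$. Its *loop* is the arc closed by the segment $\alpha'\alpha$. The loop is *trivial* if the arc coincides with this segment, which may be a single point.

The *core* of $x$ is the set of edges that meet its four arcs. The *footprint* of $x$ consists of the core and the edges adjacent to it.

**Definition 3.3.** A state $x$ is *clear* in $W$ if:

- (C1) its footprint lies in $W$;
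- (C2) all bars obtained by a sufficiently small backward rotation of $x^-$, or forward rotation of $x^+$, are free in $W$;
- (C3) every nontrivial loop is a simple closed curve whose open bounded side, called its *pocket*, lies on the inner side of the arc and is disjoint from $W$.

A move is *clear* in $W$ if both its ends are, and the interiors of the two triangles of its turn are disjoint from $W$.

An edge that crosses $x^-$ or $x^+$ also crosses the nearby bars. So (C2) implies that $W$ meets $\mathrm{seg}(x)$ only in contacts, and possibly in an edge joining the two vertices.

The *rank* of $x$ is three times the sum of the coordinates of $\lambda(x^-)+\lambda(x^+)$, which is $O(n)$. The *anchors* of $x$ are the array indices of the edges at the four contacts of $x^+$. For the pivot, we use the edge that follows it on its chain.

### 3.2. Basic operations

**Lemma 3.4.** *The states and moves satisfy determinism.*

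*Proof.* We first test whether a state or move is clear. Condition (C1) takes constant time. Condition (C2), and emptiness of the triangles, take constant time per edge of $W$.

For (C3), scan the arc, which lies in $W$, and check that it meets the closing segment only at its ends. The orientation of the loop can be read off at its lexicographically smallest vertex. By (C2), removing the loop from $W$ leaves $O(1)$ connected pieces. A crossing-parity test for one point of each piece decides whether the pocket is empty. All this takes $O(|W|)$ time and $O(1)$ words.

Now let $x\to y$ be clear in $W$, and let $v$ be the pivot of $x^+$. No bar of the turn contains a vertex of $W$ other than $v$, while $y^-$ contains such a vertex $w$. So $y^-$ is the first position after $x^+$ at which the rotating segment contains a second vertex of $W$. One scan of $W$ finds it.

The pivot of $y^+$ is $v$, or it is $w$ and $w$ is ahead of $v$. Given the pivot, (C1) and (C2) determine the type: rotate the line infinitesimally forward, and shoot both rays from the pivot until they hit $W$. We construct the at most two candidates and test them.

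Suppose that both candidates pass. Say $v\in L$; the other case is a mirror image.

- If $w\in L$, then $w$ is the pivot of a left bar, so it has an edge going strictly to the left of the line. After a small forward rotation about $v$, the front ray hits this edge near $w$. The candidate with pivot $v$ must contain $w$, so it cannot both be free and end on $R$.
- If $w\in R$, then its edges lie weakly to the right of the line, and the rotated front ray from $v$ misses them. So both candidates extend past $w$. By (C1) and (C2), both end at the first point of $W$ beyond $w$, which is not a vertex. But one candidate ends on $R$ and the other on $L$.

Both cases are contradictory, so $y$ is unique. Finally, exchanging $s$ with $t$ and reversing every segment preserves states and clearness, and reverses moves. This handles incoming moves. ∎

### 3.3. Properties of the construction

**Lemma 3.5.** *The states and moves form a track system.*

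*Proof.* For a move $x\to y$ we have $\lambda(x^-)\le\lambda(x^+)=\lambda(y^-)\le\lambda(y^+)$. Its length is therefore $3\Delta$, where $\Delta=\|\lambda(y^+)-\lambda(x^-)\|_1\ge2$. Corresponding anchors of $x$ and $y$ differ by at most $(\Delta+1)/2$.

Every edge in the footprint of $x$ or $y$ is within distance $(\Delta+5)/2\le3\Delta$ of an anchor of $x$, and also of an anchor of $y$. All conditions for clearness other than (C1) survive the deletion of edges from the window. This proves restriction.

It remains to prove contiguity. Let $U$ be a subwindow of $W$, let $x_0\to\cdots\to x_\ell$ be clear in $U$, and let $x_0$ and $x_\ell$ be clear in $W$. Let $Z$ be a maximal run of consecutive edges that belong to $W$ but not to $U$. It suffices to show that $Z$ avoids all the open triangles, the pockets, and the segments $\mathrm{seg}(x_i)$.

Since the footprints lie in $U$, the run $Z$ is disjoint from all core edges. It follows from (C2) that $Z$ misses $\mathrm{seg}(x_0)$ and $\mathrm{seg}(x_\ell)$.

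Every interval of $W$ contains an edge of $U$, so $Z$ has an endpoint $u$ in $U$. The vertex $u$ is not a contact, so by (S1) it lies on no $\mathrm{seg}(x_i)$. As $u\in U$, it lies in no open triangle or pocket. The boundaries of these regions lie in the core edges and the segments $\mathrm{seg}(x_i)$. Hence a neighborhood of $u$ avoids all triangles and pockets.

Consider the successive front doors, of $x_0^-,x_0^+,x_1^-,\dots,x_\ell^+$. Let two successive doors have contacts $(\alpha,\beta)$ and $(\alpha',\beta')$ in $L\times R$. Associate with them the closed curve that follows $R$ from $\beta$ to $\beta'$, goes straight to $\alpha'$, follows $L$ back to $\alpha$, and goes straight to $\beta$.

- For a turn, this is the counterclockwise boundary of the swept triangle.
- For a state, the four contacts are collinear. Replacing the straight pieces $\beta'\alpha'$ and $\alpha\beta$ by $\beta'\beta$ and $\alpha\alpha'$ therefore changes no winding number off their line. The result is the two loops of the front contacts. Each is trivial or, by (C3), a counterclockwise boundary of a pocket.

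Add up all these curves. The intermediate doors cancel, leaving a closed curve $\Gamma$ contained in the core edges, $\mathrm{seg}(x_0)$ and $\mathrm{seg}(x_\ell)$. The winding number of $\Gamma$ around a generic point equals the number of front triangles and front pockets containing that point.

This number is zero near $u$. The run $Z$ is connected and disjoint from $\Gamma$, so the number is zero near every point of $Z$. Thus $Z$ avoids the open front triangles and the front pockets. The same argument applies to the back doors.

Finally, suppose that $Z$ meets $\mathrm{seg}(x_i)$ for some $0<i<\ell$. As $Z$ contains no contact, it crosses a door of $x_i^-$ or $x_i^+$ transversally. That door is a side of one of the triangles, so $Z$ enters the triangle, a contradiction. ∎

### 3.4. The track of the shortest path

Let $\pi=v_0v_1\cdots v_\kappa$, with $\kappa\ge2$. For $0<i<\kappa$, a *tangent* at $v_i$ is a maximal segment of $P$ through $v_i$ whose direction lies strictly between those of $v_{i-1}v_i$ and $v_iv_{i+1}$. It is *generic* if it contains no other vertex. Order the tangents by $i$, and then by their rotation from the incoming edge to the outgoing edge.

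**Lemma 3.6.** *The generic tangents are exactly the bars that are free in the full window.*

*Proof.* Let $pq$ be a generic tangent at $v$, where $\pi$ turns left, say. Then $v$ is reflex, and its edges lie to the left of $pq$. The chords $pv$ and $vq$ cut off a back piece and a front piece of $P$. The path $\pi$ arrives at $v$ from the back piece and leaves into the front piece. It meets $pq$ only at $v$, because $pq$ is itself a shortest path. So the counterclockwise order on the boundary is $s,p,q,t,v$. Hence $v\in L$ and $p,q\in R$, and $pq$ is a free left bar.

Conversely, a free left bar lies in $P$, and $p,q,v$ are in counterclockwise order. As $p,q\in R$ and $v\in L$, the point $s$ is in the back piece and $t$ is in the front piece. So $\pi$ meets both doors. Its intersection with the bar is connected, and therefore contains $v$. This intersection is just $v$, since the bar contains no other vertex. Thus $\pi$ passes at $v$ from the back piece to the front piece, and the bar is a tangent. Right turns and right bars are symmetric. ∎

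There are finitely many non-generic tangents. Together with the changes of pivot, they divide the generic tangents into turns $T_0,\dots,T_\mu$. For $1\le i\le\mu$, let $x_i$ consist of the final limit of $T_{i-1}$ and the initial limit of $T_i$.

**Lemma 3.7.** *Each $x_i$ is a state that is clear in the full window, and the track starting at $x_1$ is $x_1\to\cdots\to x_\mu$.*

*Proof.* *(S1) and (S3).* If the pivot changes, the line contains an edge $vw$ of $\pi$. Both limits contain this edge, and its ends are their pivots.

Otherwise, the line contains a non-generic tangent at $v$, with a second vertex $w$. Then $vw$ is a diagonal, so both limits contain it. Take an edge at $w$. The nearby tangents that pass $w$ on the side of this edge end on an edge at $w$ on that side, and those on the other side do not. So $w$ is a contact, and the two types differ.

*(S2).* Appending the front door of a generic tangent to the corresponding prefix of $\pi$ gives a locally shortest path, and hence a shortest path from $s$. So two front doors do not cross. A later front door starts into the front piece of an earlier one, and therefore stays in it. Thus the front contacts move forward along $L$ and $R$. The same holds for the back contacts, using shortest paths from $t$.

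*(C1)–(C3).* Condition (C1) is trivial, and (C2) follows from Lemma 3.6. For (C3), consider a nontrivial loop of a front contact, with closing segment $\alpha\alpha'\subseteq P$. Back contacts are symmetric.

We claim that the open segment $\alpha\alpha'$ misses the chain of $\alpha$ and $\alpha'$. It is not an edge, so it can meet the boundary only at a vertex. Both $\alpha$ and $\alpha'$ lie at or ahead of the pivot $v$ of $x_i^-$, so such a vertex must be the second vertex $w$. Since both limits contain $w$, one of $\alpha,\alpha'$ is then $v$, and the other is the front end of a limit. That end is on the chain of $v$, so the pivot of that limit is on the other chain. This pivot is $w$, which proves the claim.

The loop is therefore a simple closed curve in $P$. As $P$ is simply connected, its pocket lies in the interior of $P$. This gives (C3).

*The moves.* The bars of each $T_i$ are free, so $x_i\to x_{i+1}$ is clear. A clear move $x_\mu\to y$ would have $y^-$ equal to the final limit of $T_\mu$, which lies on the line $v_{\kappa-1}t$. Since $t$ is never a pivot, $y^+$ would have pivot $v_{\kappa-1}$. A small forward rotation of $y^+$ would then give a free bar that is not a tangent, contradicting Lemma 3.6. ∎

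## 4. Shortest path in a polygon in near-linear time

### 4.1. Preparing the polygon

We still have to make $s$ and $t$ vertices, and find an initial state. We first test in linear time whether $s$ sees $t$. If it does, we output the segment $st$.

**Lemma 4.1.** *Suppose that $s$ does not see $t$. In $O(n)$ time, using $O(1)$ words, one can describe a simple polygon $P'$ with $O(n)$ vertices, among them $s'$, $s$ and $t$, such that:*

*(A) each vertex of $P'$ can be accessed in constant time;*

*(B) the shortest path from $s'$ to $t$ in $P'$ is the segment $s's$ followed by $\pi$;*

*(C) a bar of the first turn of this path is known.*

*Proof.* From $s$, shoot those axis-parallel rays that enter the interior of $P$, until they reach the boundary. Cut $P$ along them, and keep the piece containing $t$, which is found by parity tests. This piece contains $\pi$, since each cut is a shortest path from $s$. Do the same from $t$, keeping the piece containing $s$. Now $s$ and $t$ are vertices, and the interior angle at $s$ is at most $90^\circ$.

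Choose coordinates with origin $s$, in which the first edge of $R$ runs along the positive horizontal axis. Make the unit so small that the disk of radius $3$ around $s$ meets only the two edges at $s$. One scan finds such a unit. Inside this disk, the polygon lies in the first quadrant.

Along the segment from $s$ to $(1,0)$, glue on the quadrilateral with vertices
$$s'=(-2,1),\qquad(-1,-1),\qquad(1,0),\qquad s.$$
The result is a simple polygon $P'$ in which $s$ is reflex. The segment $s's$ followed by $\pi$ is locally shortest in $P'$, which gives (B). The tangent at $s$ with direction $(4,-1)$ ends on the first two sides of the quadrilateral and belongs to the first turn, which gives (C).

The boundary of $P'$ consists of $O(1)$ intervals of the input array and $O(1)$ new vertices. This gives (A). ∎

Every geometric test we use is the sign of a constant-degree polynomial in $O(1)$ coordinates. Symbolic perturbation [EM90] of $P'$ therefore provides the general position assumed in Section 3, at a constant-factor cost. In degenerate cases, the output may include vertices at which the path goes straight.

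### 4.2. The algorithm

**Theorem 4.2.** *Let $P$ be a simple polygon with $n$ vertices in read-only memory, and let $s,t\in P$. One can deterministically output the shortest path from $s$ to $t$ in $P$, in order, and compute its length,*

*(A) in $O(n\log^7n)$ time, using $O(1)$ words of work space; or*

*(B) in $O\bigl(n\log^2n/\log(2m/\log n)\bigr)$ time, using $O(m)$ words, for any $\log n\le m\le n$.*

*Proof.* Apply Lemma 4.1. Since $s$ does not see $t$, the path in $P'$ has at least two turns. Rotate the known bar to the end of its turn, as in the proof of Lemma 3.4. This gives the state $x_1$ in $O(n)$ time.

By Lemma 3.5, Theorems 2.9 and 2.6 list the track from $x_1$ within the stated bounds. By Lemma 3.7, the pivots along the track are the vertices of $\pi$ other than $t$, in order. So we output $s$, then the new pivot whenever a listed state changes the pivot, and finally $t$. The length is summed as the vertices are output. ∎

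The compressed stack of [BKL+15] computes the convex hull of a simple polygon in $O(n\log n)$ time using $O(\log n)$ words. We get near-linear time with constant space.

**Corollary 4.3.** *The convex hull of a simple polygon can be output in order in $O(n\log^7n)$ time, using $O(1)$ words.*

*Proof.* After a symbolic rotation, the leftmost vertex $s$ and the rightmost vertex $t$ are unique. Close the upper chain from $s$ to $t$ by vertical segments going up from $s$ and $t$, and a horizontal segment above the polygon. The shortest path from $s$ to $t$ in the resulting polygon is the upper hull. The lower hull is symmetric. ∎

## 5. Epilogue

The result rests on three observations.

(A) A rolling tangent can be tracked by looking only at edges with nearby indices, and a single test certifies a whole run of such steps.

(B) A failed test reveals a long jump in index, which pays for the failure.

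(C) The motion is reversible, so a failure can be undone without a saved position.

We have not tried to optimize the exponent $7$. It remains open whether linear time is possible with sublinear space. It would also be interesting to know whether a simple polygon can be triangulated in near-linear time with polylogarithmic space.
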